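\documentclass[11pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Aalt}{\mathbf A}
\newcommand{\Gr}{\mathfrak G}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Sp}{\mathsf S}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\FSym}{\operatorname{FSym}}
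\newcommand{\FAlt}{\operatorname{FAlt}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\io}{\operatorname{io}}
\newcommand{\id}{\mathrm{id}}

\title{Embeddings into simple torsion amenable groups\\
and simple groups of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We embed every countable residually finite group, and more generally every
countable residually locally finite group, in a two-generated simple
alternating full group. The embedding preserves torsion, amenability and
locally subexponential growth.

In particular, every countable residually finite amenable torsion group lies
in continuum many two-generated simple amenable torsion groups of non-uniform
exponential growth, none of which coarsely embeds in another. Their F\o lner
functions can be made larger than any prescribed function.

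We also answer, for residually locally finite groups, Nekrashevych's question
on embeddings into simple groups of intermediate growth.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $G\curvearrowright X$ be a minimal expansive action of a finitely generated
group on a Cantor set. Its alternating full group $\Aalt(G,X)$ is infinite,
simple and finitely generated \cite{NekDyn}. For suitable fragmentations of
dihedral actions it is an amenable torsion group \cite{Nek18}. Among these groups,
Zhang recently found continuum many pairwise nonisomorphic ones of exponential
growth \cite[Theorem~5.14]{Zha26}. We strengthen this existence theorem to an
embedding theorem, and we distinguish the resulting groups geometrically.

Call a group \emph{residually locally finite} (RLF) if each nontrivial element
survives in a locally finite quotient. Residually finite groups, locally finite
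groups and abelian groups are RLF. For a finite subset $S$ of a group, let
$\gamma_S(R)$ be the number of products of at most $R$ elements of $S^{\pm1}$,
and put
\[
 \omega(S)=\lim_{R\to\infty}\gamma_S(R)^{1/R}=\inf_{R\geq1}\gamma_S(R)^{1/R}.
\]
A group has \emph{locally subexponential growth} if $\omega(S)=1$ for every finite
subset $S$. A group of exponential growth has \emph{non-uniform} exponential
growth if the infimum of $\omega(S)$ over its finite generating sets is $1$.

\subsection*{Main results}

\paragraph{Embeddings into alternating full groups.}
A single construction handles torsion, amenability and growth simultaneously.

\begin{mainthm}[Simple overgroups preserving torsion, amenability and growth]
\label{thm:A}
Let $\Lambda$ be a countable RLF group. There is a minimal expansive Cantor
action whose alternating full group $L$ is infinite, simple, generated by two
elements, contains $\Lambda$, and has the following properties.
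\begin{enumerate}[label=(\roman*)]
\item If $\Lambda$ is torsion, then $L$ is torsion.
\item If $\Lambda$ is amenable, then $L$ is amenable.
\item If $\Lambda$ has locally subexponential growth, then $L$ has intermediate
growth.
\item The infimum of $\omega(S)$ over the finite generating sets of $L$ is $1$.
\end{enumerate}
\end{mainthm}

The proof is completed in Subsection~\ref{subsec:simple}. We start from an action
built from the first Grigorchuk group and adjoin finitely many involutions,
supported on a sparse sequence of clopen sets that converges to a regular point.
Some of them encode $\Lambda$. The others make the action expansive on an almost
one-to-one extension. A word of bounded length cannot distinguish the remote terms
of the sequence from their limit point. Hence any given relation of a certain
wreath product with finitary permutations survives in the new group, provided that
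the sequence is sparse enough (Proposition~\ref{pro:persistence}). This wreath
product has the required properties (Proposition~\ref{pro:model}), and finitely
many relations at each stage suffice to transfer them (Lemma~\ref{lem:relations}).

\paragraph{Simple amenable torsion groups of exponential growth.}
The free parameters of the construction control the F\o lner function both from
above and from below.

\begin{mainthm}[Continuum many coarsely incomparable simple amenable torsion groups]
\label{thm:B}
Let $\Lambda$ be a countable RLF amenable torsion group, and let $F:\N\to\N$.
There are $2^{\aleph_0}$ two-generated, infinite, simple, amenable torsion groups
$L_\lambda$ such that:
\begin{enumerate}[label=(\roman*)]
\item each $L_\lambda$ contains $\Lambda$;
\item each $L_\lambda$ has non-uniform exponential growth;
\item for every finite generating set, the F\o lner function of $L_\lambda$ is
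eventually at least $F$;
\item if $\lambda\ne\mu$, then $L_\lambda$ does not coarsely embed in $L_\mu$.
\end{enumerate}
\end{mainthm}

By (iv), these groups are pairwise non-quasi-isometric, and none is isomorphic to
a subgroup of another.

\paragraph{Simple groups of intermediate growth.}
Nekrashevych asked in \cite[Introduction]{NekSub} whether every countable group
of locally subexponential growth embeds in a simple group of intermediate growth.
The answer is positive for RLF groups.

\begin{mainthm}[Subgroups of simple groups of intermediate growth]\label{thm:C}
Every countable RLF group of locally subexponential growth embeds in
$2^{\aleph_0}$ two-generated simple groups of intermediate growth, none of which
coarsely embeds in another. They can be chosen torsion if the given group is
torsion. In particular, some two-generated simple group of intermediate growth
contains every countable abelian group, and some two-generated simple torsion
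group of intermediate growth contains every countable locally finite group.
\end{mainthm}

Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Subsection~\ref{subsec:folner}.

\subsection*{Comparison with earlier work}
Zhang obtains exponential growth from positive entropy, and separates the groups
up to isomorphism by reconstruction and counting. Theorem~\ref{thm:B} recovers the
group-theoretic conclusion of \cite[Theorem~5.14]{Zha26}, and adds two-generation
and (i)--(iv). We use Zhang's sparse markers and graph semicocycle extensions
\cite[Proposition~5.10]{Zha26}, which are related to the point explosions of
\cite{NekSub}. Our actions are not constructed as dihedral fragmentations, and we
make no assertion about the repetitivity of their orbital graphs.

The closest embedding theorem is due to Kionke and Schesler \cite{KS}: every
finitely generated residually finite amenable group embeds in a finitely generated
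simple amenable group. Theorem~\ref{thm:A} extends this to countable RLF groups and
adds the control of torsion and growth. Nekrashevych \cite{NekSub} embedded the
first Grigorchuk group in a simple torsion group of intermediate growth, and
constructed continuum many growth types of simple groups. Without simplicity,
embeddings preserving locally subexponential growth are due to Bartholdi and
Erschler \cite{BE14}; see also \cite{Sch25} for residually finite torsion groups.
Sauer and Schesler \cite{SS26} gave the first simple group of non-uniform
exponential growth, namely Thompson's group $V$, which is neither amenable nor
torsion. We know of no earlier simple example with either property.

Several of our tools are adapted from earlier work. Rapid approximation of marked
groups and the use of oscillating invariants go back to Grigorchuk \cite{Gri85}.
Inverted orbits were introduced in \cite{BE12}, and our estimate for them uses
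weights as in \cite{Bar98}. Section~\ref{sec:reduction} follows the strategy of
\cite{BE14}. Lowering the growth rate by moving lamps apart is an idea of
\cite{BE15}. Representing a group through its quotients on a sequence of disjoint
clopen sets is also the starting point of \cite{KS}.

\begin{rem}[The remaining case]
We do not know whether the RLF hypothesis can be removed. In particular,
Nekrashevych's question is not settled here for arbitrary groups.
\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec:preliminaries} collects facts about F\o lner functions, full
groups and the Grigorchuk group. Section~\ref{sec:models} introduces the finitary
models and shows that their relations persist. Section~\ref{sec:reduction} places
$\Lambda$ in a finitely generated group with locally finite approximations. The
simple groups are constructed in Section~\ref{sec:construction}.

\section{Preliminaries}\label{sec:preliminaries}

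\paragraph{Group notation.}
Groups act on the left. An \emph{involution} is an element whose square is trivial.
We write $\Fr(\Tc)$ for the free group on $\Tc$, and $\FSym$ and $\FAlt$ for the
finitary symmetric and alternating groups. Wreath products are restricted:
$P\wr_YQ=P^{(Y)}\rtimes Q$. The \emph{lamp} $\delta_y(p)\in P^{(Y)}$ has value
$p$ at $y$ and is trivial elsewhere. The cylinder of sequences beginning with a
word $v$ is $[v]$, and a \emph{prefix replacement} is a map $v\xi\mapsto v'\xi$
with $|v|=|v'|$.

\begin{convention}[The class $\Cc$]
Select any, possibly none, of the three properties: torsion, amenability, locally
subexponential growth. Let $\Cc$ be the class of countable groups with all the
selected properties. It is closed under subgroups, quotients, finite products and
finite-index overgroups. A countable group belongs to $\Cc$ if all its finitely
generated subgroups do.
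\end{convention}

\subsection*{F\o lner functions and finite sets of relations}
For a finite family $S$ in a group, let $\Fol_S(m)\in\N\cup\{\infty\}$ be the least
size of a nonempty finite set $A\subseteq\langle S\rangle$ with
\begin{equation}\label{eq:folner}
 \sum_{s\in S}|sA\mathbin\triangle A|\leq |A|/m.
\end{equation}
Allowing $A$ to lie in a larger group gives the same number, as one sees by
splitting $A$ into right cosets. Hence $\Fol_{S'}\leq\Fol_S$ for a subfamily $S'$
of $S$, and
\begin{equation}\label{eq:subgroup}
 \Fol_{S'}(m)\leq\Fol_S(Cm)\qquad\text{if }S'\subseteq\langle S\rangle,
\end{equation}
where $C$ depends on $S$ and $S'$. We also use a theorem of Delabie, Koivisto,
Le~Ma\^itre and Tessera \cite[Corollary~5.6]{DKLT}: if $\langle S'\rangle$ and
$\langle S\rangle$ are amenable and the first coarsely embeds in the second, then
for some $C$ and all $m$,
\begin{equation}\label{eq:coarse}
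 \Fol_{S'}(m)\leq C\Fol_S(Cm).
\end{equation}

\begin{lem}[Transfer by finitely many relations]\label{lem:relations}
Let $\theta$ be a homomorphism defined on a countable group $\Phi$, let
$\Sigma\subseteq\Phi$ be finite, and let $m\geq1$. There is a finite set
$\Rc(\theta,\Sigma,m)\subseteq\ker\theta\cap\langle\Sigma\rangle$ such that every
homomorphism $\rho$ of $\Phi$ killing this set satisfies the following, where
images of $\Sigma$ are regarded as families indexed by $\Sigma$.
\begin{enumerate}[label=(\roman*)]
\item If $s\in\Sigma$ and $\theta(s)$ has finite order, so does $\rho(s)$.
\item $\Fol_{\rho(\Sigma)}(m)\leq\Fol_{\theta(\Sigma)}(m)$.
\item $\omega(\rho(\Sigma))\leq e^{1/m}\omega(\theta(\Sigma))$.
\end{enumerate}
Consequently, suppose that finite sets $\Sigma_j$ increase to $\Phi$, that
$\theta_j(\Phi)\in\Cc$, and that $\rho$ kills $\Rc(\theta_j,\Sigma_j,j)$ for every
$j\geq1$. Then $\rho(\Phi)\in\Cc$.
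\end{lem}

\begin{proof}
For (i), include the appropriate powers of the elements $s$. For (iii), choose $R$
with $\gamma_{\theta(\Sigma)}(R)^{1/R}\leq e^{1/m}\omega(\theta(\Sigma))$, and
include all elements of $\ker\theta$ of $\Sigma$-length at most $2R$. Then
$\gamma_{\rho(\Sigma)}(R)\leq\gamma_{\theta(\Sigma)}(R)$.

For (ii), we may assume that the right-hand side is finite and attained by a set
$A$. Choose a lift $\tilde x\in\langle\Sigma\rangle$ of each $x\in A$, and include
$\tilde y^{-1}s\tilde x$ whenever $x,y\in A$ and $\theta(s)x=y$. The function
$\varphi=\sum_{x\in A}1_{\{\rho(\tilde x)\}}$ has level sets $A_i=\{\varphi\geq i\}$,
$i\geq1$, satisfying
\[
 \sum_i|A_i|=|A|,\qquad
 \sum_i|\rho(s)A_i\mathbin\triangle A_i|=\|\rho(s)\varphi-\varphi\|_1
 \leq|\theta(s)A\mathbin\triangle A|.
\]
So some nonempty $A_i$ satisfies \eqref{eq:folner} for $\rho(\Sigma)$.

Every finite subset of $\rho(\Phi)$ lies in $\rho(\Sigma_j)$ for all large $j$.
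Thus (i), (ii) and (iii) transfer torsion, amenability and locally subexponential
growth, respectively.
\end{proof}

\subsection*{Alternating full groups}
For a Cantor action $G\curvearrowright X$, the topological full group
$\mathbf F(G,X)$ consists of the homeomorphisms that agree locally with elements of
$G$. Its normal subgroup $\Aalt(G,X)$ is generated by the three-cycles
\[
 g_1x\mapsto g_2x\mapsto g_3x\mapsto g_1x\qquad(x\in U),
\]
where $U$ is clopen, $g_r\in G$, and the sets $g_rU$ are pairwise disjoint. If the
action is minimal, then $\Aalt(G,X)$ is infinite and simple
\cite[Theorem~4.1]{NekDyn}. The action is expansive if the translates of some
finite clopen partition separate points.

\subsection*{The Grigorchuk group and inverted orbits}
The first Grigorchuk group $\Gr=\langle a,b,c,d\rangle$ acts on
$\partial T_2=\{0,1\}^{\N}$. The generator $a$ changes the first digit, and
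\[
 b=(a,c),\qquad c=(a,d),\qquad d=(1,b),
\]
where $(g_0,g_1)$ sends $x\xi$ to $xg_x(\xi)$. The set $B=\{1,b,c,d\}$ is a Klein
four group whose orbits have at most two points. Let $Y$ be the set of eventually
zero sequences. We use the following standard facts; see \cite{Gri85} and
\cite[Chapter~VIII]{dlH}.
\begin{enumerate}[label=(G\arabic*)]
\item $\Gr$ is an infinite residually finite torsion group of subexponential
growth. In particular, $\Gr\in\Cc$.
\item Every prefix replacement $[v]\to[v']$ is the restriction of an element of $\Gr$.
\item If $\xi\in[v]$, some element of $\Gr$ supported in $[v]$ moves $\xi$.
\item $Y$ is the orbit of $0^\infty$, and each $g\in\Gr$ acts on $[0^l]$ by a
prefix replacement for all large $l$.
\end{enumerate}
Here (G2) combines level transitivity with self-replication. For (G3), the rigid
stabilizer of $v$ is nontrivial and is normalized by the stabilizer of $v$, which
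acts minimally on $[v]$. Fact (G4) follows from (G2) and the recursion.

We need the inverted orbit estimate of \cite{BE12} uniformly in the base point.
The \emph{trajectory} of a point $y$ under a word $s_R\cdots s_1$ is the sequence
of points $s_e\cdots s_1y$, $0\leq e\leq R$.

\begin{lem}[Uniformly sublinear inverted orbits]\label{lem:inverted}
There are $C$ and $\alpha<1$ such that, for every word of length at most $R\geq1$
in $a,b,c,d$ and every $\xi\in\partial T_2$, at most $CR^\alpha$ points have a
trajectory passing through $\xi$.
\end{lem}

\begin{proof}
Put $D(\xi)=B\xi\cup Ba\xi$. Let $\io(w)$ be the maximum, over $\xi$, of the number
of points whose trajectory under $w$ meets $D(\xi)$. Give $a,b,c,d$ the weights
$3,3,2,1$, and let $\|w\|$ be the total weight of $w$. Since $|D(\xi)|\leq4$, we
have $\io(w)\leq4(\|w\|+1)$.

Replacing two adjacent letters from $\{b,c,d\}$ by their product does not increase
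the weight. It does not change $\io(w)$, because $D(\xi)$ is $B$-invariant. Do this
as long as possible, without cancelling any letters $a$. For $x\in\{0,1\}$, let
$w_x$ be the word applied to $y$, letter by letter, when $w$ is applied to $xy$.
If $\xi'$ is $\xi$ with its first digit deleted, then
\[
 D(\xi)=\{0\xi',\,0(a\xi')\}\cup1(B\xi').
\]
So deleting the first digit maps $D(\xi)$ into $D(\xi')$, and
$\io(w)\leq\io(w_0)+\io(w_1)$.

A letter $s=b,c,d$ contributes the weight $5,4,3$, respectively, to the pair
$w_0,w_1$. This is at most $\frac56(\|s\|+3)$. The number of such letters exceeds
the number of letters $a$ by at most one. Hence
$\|w_0\|+\|w_1\|\leq\frac56(\|w\|+3)$. After $k$ iterations we have $2^k$ words of
total weight at most $(5/6)^k\|w\|+3\cdot2^k$. Therefore
\[
 \io(w)\leq12(5/6)^kR+16\cdot2^k.
\]
Taking $k=\lceil\log R/\log(12/5)\rceil$ proves the lemma with
$\alpha=\log2/\log(12/5)$.
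\end{proof}

\section{Finitary models and containing groups of alternating full groups}
\label{sec:models}

\subsection{The base action and its finitary models}
Put
\[
 Z=\prod_{i\geq1}\{0,\ldots,i\},\qquad X=\partial T_2\times Z,\qquad
 I=\{1,\ldots,10\}.
\]
The factor $Z$ will make room for arbitrary locally finite groups. We call the sets
$\{i\}\times X$ \emph{sheets}. Write
\[
 o=(0^\infty,0^\infty),\qquad o_i=(i,o),\qquad N_{l,n}=[0^l]\times[0^n]\subseteq X.
\]
Let $\Oc\subset I\times X$ be the set of points whose two sequences are eventually
zero. For $\sigma\in\Alt(I)$ and $U\subseteq X$, let $\sigma_U$ send $(i,x)$ to
$(\sigma(i),x)$ if $x\in U$, and fix it otherwise. We identify $\sigma$ with
$\sigma_X$.

An \emph{$(l,n)$-cell} is a set $\{i\}\times[v]\times[u]$ with $|v|=l$ and $|u|=n$.
Let $V_{l,n}$ be the set of these cells. The group $\Sym(V_{l,n})$ acts on
$I\times X$ by prefix replacements, that is, by permuting the cells and keeping
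both tails. Since $\Sym(V_{l,n})\leq\Alt(V_{l+1,n})$, the directed union
\[
 \Sp=\bigcup_{l,n}\Sym(V_{l,n})
\]
is simple. Let $\Gr$ act on the first coordinate of $X$, so that $\Gr^I$ acts on
$I\times X$, and put
\[
 K_n=\bigl\langle\Gr^I,\ \Sym(V_{l,n})\ (l\geq0)\bigr\rangle,\qquad
 K=\bigcup_nK_n=\langle\Gr^I,\Sp\rangle.
\]
By the recursion defining $\Gr$, a finite subset of $K_n$ lies in
$\Gr\wr\Sym(V_{l,n})$ for all large $l$, where the copies of $\Gr$ act on the binary
tails. Hence $K\in\Cc$. By (G4), the set $\Oc$ is $K$-invariant, and:
\begin{equation}\label{eq:regular}
 \parbox{0.82\textwidth}{if $h\in K_n$ and $l$ is large, then $h$ maps each cell
 $\{i\}\times N_{l,n}$ onto an $(l,n)$-cell by a prefix replacement.}
\end{equation}

\begin{Def}[Finitary model]
For a countable group $P$, put
\[
 W(P)=\bigl(P\wr_{\Oc}\FSym(\Oc)\bigr)\rtimes K,
\]
where $K$ acts on the first factor through its action on $\Oc$. For
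$\sigma\in\Alt(I)$, let $\sigma_o\in\FSym(\Oc)$ be the permutation
$o_i\mapsto o_{\sigma(i)}$.
\end{Def}

\begin{pro}[Growth of the finitary model]\label{pro:model}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $P\in\Cc$, then $W(P)\in\Cc$.
\item Let $P$ be any countable group, let $s_0,\ldots,s_5\in P$ be involutions, let
$S\subset K$ be a finite set containing $\Alt(I)$, and let $\varepsilon>0$. There
are $g_0,\ldots,g_5\in\Gr^I$ such that
\[
 \omega\bigl(S\cup\{\sigma_o:\sigma\in\Alt(I)\}
 \cup\{\delta_{g_io_1}(s_i):0\leq i\leq5\}\bigr)\leq e^\varepsilon.
\]
\end{enumerate}
\end{pro}

\begin{proof}
The group $P\wr_\Oc\FSym(\Oc)$ is a directed union of groups $P\wr\Sym(n)$. Torsion
and amenability are preserved by extensions, so only growth needs an argument.

Take finite sets $S\subset K$, $\Theta\subset\Oc$ and $S_P\subset P$. Consider the
generators $S$, $\Sym(\Theta)$ and $\delta_y(s)$, for $y\in\Theta$ and $s\in S_P$.
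Every finitely generated subgroup of $W(P)$ lies in a group generated in this way.
Let $u_R\cdots u_1$ be a word in these generators and their inverses, and let
$h_e\in K$ be the image of $u_e\cdots u_1$ in $K$. The word equals $h_R\mu$, where
$\mu$ is the ordered product of the elements $h_e^{-1}u_eh_e$ over the letters $u_e$
from $P\wr_\Oc\FSym(\Oc)$. Thus
\[
 \mu\in P\wr\Sym(\Delta),\qquad\Delta=\bigcup_eh_e^{-1}\Theta.
\]

Choose $l,n$ with $S\subset\Gr\wr\Sym(V_{l,n})$. On each initial cell, the
successive elements $h_e$ keep the $Z$-tail and move the binary tail along one word
of length $O(R)$ in $a,b,c,d$. Lemma~\ref{lem:inverted} gives
\[
 |\Delta|\leq q:=\lceil C|\Theta|R^\alpha\rceil,
\]
with $C$ depending only on $S$. In an orbital graph of $\Gr$, every vertex has at
most two neighbors other than itself. So, after increasing $C$, at most
$C|\Theta|R$ points lie within $S$-distance $R$ of $\Theta$. The number of
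possibilities for $h_R$, $\Delta$ and the permutation part of $\mu$ is therefore
at most
\[
 \beta(R)=\gamma_S(R)\,(C|\Theta|R+1)^q\,q!\,.
\]
This function is subexponential and depends only on $S$ and $|\Theta|$.

The $S_P$-lengths of the lamp values of $\mu$ have sum at most $R$. If $P$ has
locally subexponential growth, then for each $\varepsilon>0$ we have
$\gamma_{S_P}(r)\leq C_\varepsilon e^{\varepsilon r}$ for all $r$. This leaves at
most $(R+1)^qC_\varepsilon^qe^{\varepsilon R}$ choices for the lamp values, which
proves (i).

For (ii), take $\Theta=\{o_1,\ldots,o_{10}\}\cup\{g_0o_1,\ldots,g_5o_1\}$, so that
$|\Theta|\leq16$ for any choice of the $g_i$. Using this bound in $q$ and $\beta$,
first choose $R$ with $7^q\beta(R)\leq e^{\varepsilon R}$. Then choose the points
$g_io_1$ at mutual $S$-distance greater than $R$; this is possible because
$\Gr^Io_1$ is infinite. Each lamp value of $\mu$ is the product of the lamp letters
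met by one point of $\Oc$ along its trajectory. As $\Alt(I)\subseteq S$, each letter
moves this point by $S$-distance at most one. The point thus visits at most one of
the $g_io_1$, and the lamp value lies in $\{1,s_0,\ldots,s_5\}$. So the ball of
radius $R$ has at most $7^q\beta(R)$ elements.
\end{proof}

\subsection{Blocks and persistence of relations}\label{subsec:blocks}
Let $P$ be generated by involutions $s_0,\ldots,s_5$. Fix an enumeration of its
\emph{relations}, meaning the elements of the kernel of
$\Fr(t_0,\ldots,t_5)\to P$. Let $\Tc$ consist of $t_0,\ldots,t_5$ and one letter
$t_\sigma$ for each involution $\sigma\in\Alt(I)$. Put
\[
 \Phi_n=K_n*\Fr(\Tc),\qquad\Phi=K*\Fr(\Tc).
\]
For $w\in\Phi$ and a tuple $\mathbf x=(x_t)_{t\in\Tc}$ of permutations of
$I\times X$, let $w(\mathbf x)$ be the result of substituting $x_t$ for $t$. Tuples
are multiplied entrywise. For $\mathbf p\in K^\Tc$, let
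$\theta_{\mathbf p}:\Phi\to W(P)$ be the identity on $K$, with
\[
 \theta_{\mathbf p}(t_i)=p_{t_i}\,\delta_{o_1}(s_i),\qquad
 \theta_{\mathbf p}(t_\sigma)=p_{t_\sigma}\,\sigma_o.
\]

\begin{Def}[Blocks]
A \emph{block of precision $k$} over a clopen set $U\subseteq X$ is a tuple
$\mathbf x\in\Sp^\Tc$ of involutions such that $x_{t_\sigma}=\sigma_U$, while
$x_{t_0},\ldots,x_{t_5}$ are supported in $\{1\}\times U$ and satisfy the first $k$
relations of $P$.
\end{Def}

The product of any family of blocks over pairwise disjoint sets is a well-defined
tuple of permutations of $I\times X$.

\begin{pro}[Persistence of relations]\label{pro:persistence}
Let $\mathbf p\in K_n^\Tc$ and $w\in\Phi_n\cap\ker\theta_{\mathbf p}$. For all large
$l$, the following holds. If $\mathbf x$ is the product of a finite or infinite
family of blocks $\mathbf x_\nu$ of precision $l$ over pairwise disjoint sets
$U_\nu\subseteq N_{l,n}$, then $w(\mathbf p\mathbf x)=1$.
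\end{pro}

\begin{proof}
Substituting $p_tt$ for $t$ reduces the statement to $\mathbf p=\mathbf1$.
Projecting $W(P)$ to $K$ shows that $w(\mathbf1)=1$. Hence
\[
 w=\prod_eh_e\tau_e^{\pm1}h_e^{-1},\qquad h_e\in K_n,\quad\tau_e\in\Tc.
\]
Let $\Delta$ be the finite set of all points $h_eo_i$. Define
$\mu_e\in\Fr(t_0,\ldots,t_5)\wr\Sym(\Delta)$ to be the lamp $\delta_{h_eo_1}(t_i)$
if $\tau_e=t_i$, and the permutation $h_eo_i\mapsto h_eo_{\sigma(i)}$ if
$\tau_e=t_\sigma$. Put $\mu=\prod_e\mu_e^{\pm1}$, with the same signs as in $w$.
The substitution $t_i\mapsto s_i$ sends $\mu$ to $\theta_{\mathbf1}(w)=1$. So $\mu$
has trivial permutation part, and its finitely many lamp values are relations of $P$.

Take $l$ so large that these are among the first $l$ relations and that
\eqref{eq:regular} holds for all $h_e$. Each $y\in\Delta$ is then the point with zero
tails in its $(l,n)$-cell, so distinct points of $\Delta$ lie in distinct cells.
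Identify the cell of $y$ with $\{y\}\times N_{l,n}$ by prefix replacement. In these
coordinates,
\[
 h_e(i,x)=(h_eo_i,x)\qquad(i\in I,\ x\in N_{l,n}).
\]
Thus $h_ex_{\tau_e}h_e^{-1}$ preserves each set $\Delta\times U_\nu$ and is trivial
outside their union. On $\Delta\times U_\nu$ it acts as $\mu_e$, with
$t_0,\ldots,t_5$ replaced by the corresponding entries of $\mathbf x_\nu$, viewed as
permutations of $U_\nu$. These entries satisfy the first $l$ relations. Hence
$w(\mathbf x)$ is trivial on every $\Delta\times U_\nu$.
\end{proof}

\subsection{A containing group of finite index}
The next statement plays the role of the containing fragmentation in
\cite[Proposition~3.20]{Zha26}. Its proof uses the commutator argument familiar from
the finite generation of alternating full groups \cite{NekDyn}. We use the notation
$\sigma_U$ over any space.

\begin{pro}[Containment of the alternating full group]\label{pro:containment}
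Let $G$ be generated by finitely many involutions and act faithfully and minimally on
a Cantor set $\widehat X$. Let $\widehat E$ be a clopen set whose translates separate
points. Then $G\wr_I\Alt(I)\curvearrowright I\times\widehat X$ is minimal and
expansive. Its alternating full group $L$ is the commutator subgroup of
\[
 H_0=\bigl\langle G\wr_I\Alt(I),\ \sigma_{\widehat E}\ (\sigma\in\Alt(I))\bigr\rangle,
\]
and $[H_0:L]<\infty$.
\end{pro}

\begin{proof}
Minimality and expansivity are immediate. Consider the clopen sets $U$ such that
$\sigma_U\in H_0$ for all $\sigma\in\Alt(I)$. They include $\widehat E$ and are closed
under complements and translation by $G$. They are closed under intersections, since
$[\sigma_U,\tau_{U'}]=[\sigma,\tau]_{U\cap U'}$ and $\Alt(I)$ is perfect. They
separate points, so by compactness they include all clopen sets.

After splitting domains, $L$ is generated by three-cycles
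\[
 (i_1,g_1x)\mapsto(i_2,g_2x)\mapsto(i_3,g_3x)\mapsto(i_1,g_1x)\qquad(x\in U),
\]
with $g_r\in G$ and pairwise disjoint sets $\{i_r\}\times g_rU$. If the $i_r$ are
distinct, this is a $G^I$-conjugate of $(i_1\,i_2\,i_3)_U$, so it lies in $H_0$. In
general, choose six distinct indices $j_r,j_r'$ outside $\{i_1,i_2,i_3\}$. The three
elements $(i_r\,j_r\,j_r')_{g_rU}\in H_0$ have disjoint supports, and conjugation by
their product replaces $i_r$ by $j_r$. Hence $L\leq H_0$.

The group $H_0$ lies in the topological full group, so $L$ is normal in $H_0$. All
elements $\sigma_U$ belong to $L$. Thus $H_0/L$ is generated by the images of the ten
factors of $G^I$, and these images coincide. Since the factors commute, $H_0/L$ is
abelian. It is generated by finitely many involutions, so it is finite. As $L$ is
perfect, $L=[H_0,H_0]$.
\end{proof}

\section{Reduction to a finitely generated group}\label{sec:reduction}

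We adapt the embedding of \cite{BE14}, keeping track of torsion, amenability and
locally finite quotients.

\begin{lem}[A perfect overgroup]\label{lem:perfect}
Every RLF group $\Lambda\in\Cc$ embeds in a perfect RLF group $\Lambda^*\in\Cc$
generated by involutions.
\end{lem}

\begin{proof}
Regard $D_n=\Lambda\wr\Sym(n!)$ as a group of monomial matrices, and embed it in
$D_{n+1}$ by $x\mapsto\operatorname{diag}(x,\ldots,x)$. Let $D$ be the union, so that
$\Lambda=D_1\leq D$. For $n\geq2$ we have
$D_n^{\rm ab}=\Lambda^{\rm ab}\times\Z/2\Z$, and the embedding induces multiplication
by $n+1$. Hence $D^{\rm ab}$ is a $\Q$-vector space.

Each $x\in D_n$ has an $(n+1)$st root in $D_{n+1}$, namely a block-cyclic matrix with
one block $x$ and $n$ identity blocks. Taking successive roots, we extend
$k\mapsto g^k$ to a homomorphism $\Q\to D$, $r\mapsto g^r$, for each $g\in\Lambda$.
Choose a finite or infinite list $g_1,g_2,\ldots\in\Lambda$ giving a basis of
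$\Lambda^{\rm ab}\otimes\Q$, and let $\phi_i:\Lambda\to\Q$ be the coordinate
homomorphisms. Then
\[
 g\longmapsto\bigl(g,\,g_1^{-\phi_1(g)},\,g_2^{-\phi_2(g)},\ldots\bigr)
\]
embeds $\Lambda$ in $D^{(\N)}$. The entries of each image have sum zero in
$D^{\rm ab}$.

Let $\Lambda^*$ be the normal closure of $\FAlt(\N)$ in $D\wr_\N\FAlt(\N)$. It is
perfect and generated by involutions, because $\FAlt(\N)$ is. Modulo $\Lambda^*$, the
coordinate copies of $D$ are identified, so their common image is abelian. Hence
$\Lambda^*$ contains the above copy of $\Lambda$.

Every finitely generated subgroup of $D\wr_\N\FAlt(\N)$ embeds in some
$\Lambda\wr\Sym(n)$, so $\Lambda^*\in\Cc$. A locally finite quotient of $\Lambda$
induces, entry by entry, a locally finite quotient of $D\wr_\N\FAlt(\N)$. These
quotients separate its elements, so $\Lambda^*$ is RLF.
\end{proof}

\begin{pro}[A finitely generated overgroup with locally finite approximations]
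\label{pro:reduction}
Let $\Lambda^*$ be as in Lemma~\ref{lem:perfect}. There are a group $P_1\in\Cc$
containing $\Lambda^*$ and generated by involutions $s_1,\ldots,s_5$, countable locally
finite groups $Q_k$, and homomorphisms
\[
 \psi_k:\Lambda^**\Fr(t_1,\ldots,t_5)\longrightarrow Q_k\qquad(k\geq1)
\]
such that:
\begin{enumerate}[label=(\roman*)]
\item the elements $\psi_k(t_i)$ are involutions;
\item every element of the kernel of the natural map to $P_1$, $t_i\mapsto s_i$, is
killed by $\psi_k$ for all large $k$;
\item if $1\ne g\in\Lambda^*$, then $\psi_k(g)\ne1$ for all large $k$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\iota_1,\iota_2,\ldots$ be involutions generating $\Lambda^*$. Put
\[
 \eta=0^\infty,\qquad y_r=0^r10^\infty,\qquad
 \Gamma=\Lambda^*\wr_Y\Gr,\qquad\Psi=\Gamma*\Fr(t),
\]
and identify $\Lambda^*$ with $\delta_\eta(\Lambda^*)$. Let $\epsilon$ have order two.
The group $\Gamma^+=(\Lambda^*\times\langle\epsilon\rangle)\wr_Y\Gr$ embeds in
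$W(\Lambda^*\times\langle\epsilon\rangle)$, so it belongs to $\Cc$. Fix finite sets
$\Sigma_j$ increasing to $\Psi$. We choose $r_1<r_2<\cdots$ inductively and put
\[
 \varphi_n=\prod_{j\leq n}\delta_{y_{r_j}}(\iota_j),\qquad\varphi_0=1.
\]

Let $\vartheta_j:\Psi\to\Gamma^+$ be the identity on $\Gamma$ and send $t$ to
$\varphi_{j-1}\delta_\eta(\epsilon)$. Take $w\in\ker\vartheta_j$. Then
$w(\varphi_{j-1}t)$ is a product of conjugates $g_e\mu_et^{\pm1}\mu_e^{-1}g_e^{-1}$,
with $g_e\in\Gr$ and $\mu_e\in(\Lambda^*)^{(Y)}$, in which each point of $Y$ occurs an
even number of times as $g_e\eta$. Take $r$ so large that the set
$\{y_{r'}:r'\geq r\}$ avoids the supports of all $\mu_e$, and that each $g_e$ acts on
$[0^r]$ by a prefix replacement. Let $x\in(\Lambda^*)^{(Y)}$ be an involution supported
in that set. The corresponding conjugate of $x$ is $g_exg_e^{-1}$. It depends only on
$g_e\eta$, and different points $g_e\eta$ give disjoint supports. Hence
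$w(\varphi_{j-1}x)=1$.

Choose $r_j$ large enough in this sense for all $w\in\Rc(\vartheta_j,\Sigma_j,j)$.
These words then satisfy $w(\varphi_n)=1$ for all $n\geq j$. By
Lemma~\ref{lem:relations},
\[
 P_1=\Psi\big/\{w:w(\varphi_n)=1\text{ for all large }n\}
\]
belongs to $\Cc$. It contains $\Gamma$. Let $s_1,\ldots,s_5$ be the images of
$a,b,c,d,t$; they are involutions. Let $P_0$ be the subgroup they generate.

To see that $P_0=P_1$, use (G3) to find $g\in\Gr$ supported in $[0^{r_j}1]$ and moving
$y=y_{r_j}$. For $n\geq j$,
\[
 \varphi_ng\varphi_ng^{-1}=\delta_y(\iota_j)\,\delta_{gy}(\iota_j).
\]
So this element lies in $P_0$. After conjugation, $P_0$ contains
$e_j=\delta_\eta(\iota_j)\delta_{u_j}(\iota_j)$ for some $u_j\ne\eta$. By (G3), we can
move $u_j$ while fixing $\eta$. For given $i\ne j$, we may thus assume $u_i\ne u_j$, and
then $[e_i,e_j]=\delta_\eta([\iota_i,\iota_j])$. Conjugation by the $e_j$ shows that
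$P_0\cap\Lambda^*$ is normal in $\Lambda^*$. Since $\Lambda^*$ is perfect, it follows
that $\Lambda^*\leq P_0$, and so $P_0=P_1$.

Finally, choose a decreasing sequence of normal subgroups $M_m$ of $\Lambda^*$, with
trivial intersection and locally finite quotients. For $m>r_n$, define
\[
 \psi_{n,m}:\Lambda^**\Fr(t_1,\ldots,t_5)\longrightarrow
 (\Lambda^*/M_m)\wr\Sym(\{0,1\}^m)
\]
as follows. Send $\Lambda^*$ to the lamps at $0^m$, and $t_1,\ldots,t_4$ to the
permutations induced by $a,b,c,d$. Send $t_5$ to the involution obtained from
$\varphi_n$ by truncating the positions of its lamps to length $m$ and reducing their
values modulo $M_m$.

An element of the kernel in (ii) becomes trivial in $\Gamma$ under
$t_5\mapsto\varphi_n$ for all large $n$. For fixed $n$, this computation involves
finitely many points of $Y$, and their truncations are distinct for large $m$. So the
element is killed by $\psi_{n,m}$ for all large $m$. Enumerate the kernel, and let
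$\psi_k=\psi_{n,m}$, with $n$ and then $m\geq k$ chosen so that its first $k$ elements
are killed.
\end{proof}

\section{Construction via sparse blocks and almost one-to-one extensions}
\label{sec:construction}

Fix an RLF group $\Lambda\in\Cc$, and take $\Lambda^*$, $P_1$, $Q_k$ and $\psi_k$ from
Section~\ref{sec:reduction}. We use Subsection~\ref{subsec:blocks} with
\[
 P=\langle s_0\rangle\times P_1,\qquad s_0\text{ of order two}.
\]
By Proposition~\ref{pro:model}, $W(P)\in\Cc$.

\subsection{The sequence of blocks}\label{subsec:sequence}
For $n<n'$, let $\Sp(n,n')$ be the group of homeomorphisms of $Z$ that permute the
cylinders of length $n'$ inside $[0^n]$ by prefix replacements and fix all other points.
It is a symmetric group of degree $(n'+1)!/(n+1)!$. Put
$\Sp(n,\infty)=\bigcup_{n'}\Sp(n,n')$.

Every countable locally finite group embeds in $\Sp(n,\infty)$. Indeed, write it as an
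increasing union of finite groups $A_i$. A free action of $A_i$ on the cylinders of one
length induces a free action on those of every greater length. Once their number is
divisible by $|A_{i+1}|$, this action extends to a free action of $A_{i+1}$.

Let $\Sigma_0\subset\Phi_0$ consist of $\Tc$, of $\Alt(I)$, and of the generators
$a,b,c,d$ on each sheet. Fix finite sets $\Sigma_j\subset\Phi_{j-1}$, $j\geq1$,
increasing to $\Phi$. We construct integers $0=n_1<n_2<\cdots$ and
$0=l_0<l_1<\cdots$, and blocks $\mathbf x_j\in K_{n_{j+1}}^\Tc$ over the sets
\[
 U_j=[0^{l_j}1]\times[0^{n_j}].
\]
At the start of stage $j$, we know $n_j$ and
$\mathbf p_j=\mathbf x_1\cdots\mathbf x_{j-1}\in K_{n_j}^\Tc$. Write
$\theta_j=\theta_{\mathbf p_j}$.

\paragraph{Step 1: the relations and the depth.}
Let $S_j$ consist of $\Sigma_0\setminus\Tc$ and the entries $p_{j,t}$ of $\mathbf p_j$.
Apply Proposition~\ref{pro:model}(ii) to $S_j$ and $\varepsilon=1/j$, and use the
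resulting elements $g_i$ to form
\[
 \Sigma_j'=S_j\cup\{p_{j,t_\sigma}^{-1}t_\sigma\}_\sigma
 \cup\{g_i\,p_{j,t_i}^{-1}t_i\,g_i^{-1}\}_{0\leq i\leq5}\subset\Phi_{n_j}.
\]
Then
\begin{equation}\label{eq:slow}
 \Sigma_0\subset\langle\Sigma_j'\rangle,\qquad\omega(\theta_j(\Sigma_j'))\leq e^{1/j}.
\end{equation}
Choose any finite set $\Rc_j\subset\Phi_{n_j}\cap\ker\theta_j$ containing
$\Rc(\theta_j,\Sigma_j,j)$ and $\Rc(\theta_j,\Sigma_j',j)$. Then choose any
$l_j\geq l_{j-1}+2$ for which Proposition~\ref{pro:persistence} applies to all
$w\in\Rc_j$, with $n=n_j$ and $\mathbf p=\mathbf p_j$.

\paragraph{Step 2: the block.}
Choose any integer $q_j\geq1$. Next choose $k_j\geq j$ so that the elements
$s_0,\psi_{k_j}(t_1),\ldots,\psi_{k_j}(t_5)$ of $\langle s_0\rangle\times Q_{k_j}$
satisfy the first $l_j$ relations of $P$. This is possible by
Proposition~\ref{pro:reduction}(ii). Regard $Q_{k_j}$ as a subgroup of
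$\Sp(n_j,\infty)$.

The free product of three groups of order two is residually finite. So there are
involutions $u_1,u_2,u_3\in\Sp(n_j,\infty)$ such that no nonempty word in them of length
at most $q_j$, with consecutive letters distinct, is trivial. Take $n_{j+1}>n_j$ such
that $\Sp(n_j,n_{j+1})$ contains these three elements and all $\psi_{k_j}(t_i)$.

Put $x_{j,t_\sigma}=\sigma_{U_j}$. The other entries of $\mathbf x_j$ act on the first
sheet as follows, and fix all remaining points.
\begin{itemize}
\item For $1\leq i\leq5$, the entry $x_{j,t_i}$ acts on $[0^{l_j}10]\times Z$ as
$\id\times\psi_{k_j}(t_i)$.
\item The entry $x_{j,t_0}$ acts on $O\times Z$ as $\id\times u_O$, where $O$ runs through
a finite partition of $[0^{l_j}11]$ into cylinders and $u_O\in\Sp(n_j,n_{j+1})$ is an
involution. The cylinders
\[
 O_1=[0^{l_j}1100],\qquad O_2=[0^{l_j}1101],\qquad O_3=[0^{l_j}1110]
\]
carry $u_1,u_2,u_3$. We subdivide $[0^{l_j}1111]$ so that every involution of
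$\Sp(n_j,n_{j+1})$ is carried by some piece.
\end{itemize}
The involution $x_{j,t_0}$ commutes with $x_{j,t_1},\ldots,x_{j,t_5}$. Hence
$\mathbf x_j$ is a block of precision $l_j$ over $U_j$, and its entries lie in
$K_{n_{j+1}}$. This completes stage $j$.

\paragraph{The resulting groups.}
Put $\mathbf x=\prod_j\mathbf x_j$ and $E=\bigcup_jU_j$, so that
$x_{t_\sigma}=\sigma_E$. The disjoint clopen sets $U_j$ converge to $o$. Thus $E$ is open
with boundary $\{o\}$, and $x_{t_i}$ acts on the first sheet by an involutive
homeomorphism $f_i$ of $X$. Define
\[
 G_0=\langle\Gr,f_0\rangle\leq G=\langle\Gr,f_0,\ldots,f_5\rangle,\qquad
 X^\circ=(\partial T_2\setminus Y)\times Z.
\]
The set $X^\circ$ is dense and $G$-invariant, and $I\times X^\circ$ is invariant under
$K$ and all $x_t$. Let $\rho(w)$ be the restriction of $w(\mathbf x)$ to
$I\times X^\circ$, and put $H=\rho(\Phi)$.

For $i\geq j$, the block $\mathbf x_i$ has precision $l_j$, and
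$U_i\subseteq N_{l_j,n_j}$. By Proposition~\ref{pro:persistence} and
Lemma~\ref{lem:relations},
\begin{equation}\label{eq:H}
 \rho(\Rc_j)=\{1\}\quad(j\geq1),\qquad\text{and hence}\qquad H\in\Cc.
\end{equation}

\subsection{The simple group}\label{subsec:simple}

\begin{lem}[Prefix replacements and separation of points]\label{lem:separation}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every prefix replacement between cylinders $[v]\times[u]$ of $X$ agrees locally
with elements of $G_0$. In particular, $G\curvearrowright X$ is minimal.
\item For distinct $x,x'\in X$, some $g\in G_0$ satisfies $gx\in E$ and
$gx'\notin\overline E$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J$ be generated by the $\Gr$-conjugates of $f_0$. It fixes the first coordinate of
$X$. Fix $\xi\in\partial T_2$, and consider the group of all $u\in\Sp(0,\infty)$ such that
$\id\times u$ agrees with an element of $J$ on $O\times Z$, for some neighborhood $O$ of
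$\xi$. Since $\Gr$ moves $\xi$ into any cylinder, this group contains every involution of
every $\Sp(n_i,n_{i+1})$. It therefore contains these symmetric groups. Those with $i<j$
generate a group acting transitively, by prefix replacements, on the cylinders of length
$n_j$: one turns the successive segments of a word into zeros. Together with (G2), this
proves (i). It also shows:
\begin{equation}\label{eq:move}
 \text{if }\xi\in[0^{l_j}1]\text{ and }z\in Z,\text{ then some element of }J
 \text{ moves }(\xi,z)\text{ into }U_j.
\end{equation}

For (ii), write $x=(\xi,z)$ and $x'=(\xi',z')$. Suppose first that $\xi\ne\xi'$, and let
$p$ be the length of their longest common prefix. If $p$ is not one of
$l_1,l_2,\ldots$, take $l_j>p$ and $g\in\Gr$ with $g\xi\in[0^{l_j}1]$; then
$g\xi'\in[0^p1]$. If $p=l_j$, take $g\in\Gr$ with $g\xi'\in[0^{p+1}1]$; then
$g\xi\in[0^{l_j}1]$, and $p+1$ is not one of the $l_i$. In both cases $g\xi'$ lies outside
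the projection of $\overline E$ to $\partial T_2$. Now apply \eqref{eq:move}.

If $\xi=\xi'$, choose $j$ such that $z$ and $z'$ lie in different cylinders of length
$n_j$. Every group $\Sp(n_i,n_{i+1})$ permutes these cylinders. So $gx$ and $gx'$ have
equal first coordinates and different $Z$-prefixes of length $n_j$, for every $g\in G_0$.
Choose $g$ with $gx\in U_j$. Then $gx'$ lies in $[0^{l_j}1]\times(Z\setminus[0^{n_j}])$,
an open set disjoint from $E$.
\end{proof}

We make $E$ clopen by the graph semicocycle extension, as in
\cite[Proposition~5.10]{Zha26}. Put
\[
 \widehat X=\overline{\bigl\{\bigl(x,(1_E(gx))_{g\in G}\bigr):x\in X^\circ\bigr\}}
 \subset X\times\{0,1\}^G,
\]
with the action $h(x,\chi)=(hx,\,g\mapsto\chi(gh))$ and the projection
$\pi:\widehat X\to X$. The orbit of a point of $X^\circ$ avoids $o$, the only
discontinuity of $1_E$. So the fibers over $X^\circ$ are singletons, and we identify
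$X^\circ$ with a dense subset of $\widehat X$. A nonempty closed invariant subset of
$\widehat X$ projects onto $X$ and therefore contains $X^\circ$. Hence
$G\curvearrowright\widehat X$ is minimal, and $\widehat X$ is a Cantor set.

The clopen set $\widehat E=\{(x,\chi):\chi(1)=1\}$ satisfies
$\pi^{-1}(E)\subseteq\widehat E\subseteq\pi^{-1}(\overline E)$. Its translates separate
points in the same fiber by definition, and points in different fibers by
Lemma~\ref{lem:separation}(ii). Thus Proposition~\ref{pro:containment} applies. Put
\[
 L=\Aalt\bigl(G\wr_I\Alt(I),\,I\times\widehat X\bigr).
\]
We identify the elements of the topological full group of this action with their
restrictions to the dense invariant set $I\times X^\circ$.

\begin{pro}[Finite index and the embedding]\label{pro:embedding}
The set $\rho(\Sigma_0)$ generates $H$. Moreover,
\[
 \Sp\leq L=[H,H],\qquad[H:L]<\infty,
\]
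and $\Lambda^*$ embeds in $L$.
\end{pro}

\begin{proof}
The involutions of $\Alt(I)$ generate it. So $\rho(\Sigma_0)$ generates the group $H_0$ of
Proposition~\ref{pro:containment}, and $H=\langle H_0,\Sp\rangle$. By
Lemma~\ref{lem:separation}(i), every element of $\Sp$ agrees with elements of
$G\wr_I\Alt(I)$ on the pieces of a finite clopen partition of $I\times X$. Pulling back
this partition shows that $\Sp$ lies in the topological full group on
$I\times\widehat X$. The normal subgroup $\Sp\cap L$ of the simple group $\Sp$ contains
$\Alt(I)$. Hence $\Sp\leq L\leq H_0$ and $H=H_0$. This proves the first assertions.

For $g\in\Lambda^*$, let $\beta(g)$ act on $\{1\}\times[0^{l_j}10]\times Z$ as
$\id\times\psi_{k_j}(g)$ for every $j$, and trivially elsewhere. By
Proposition~\ref{pro:reduction}(iii), this defines a faithful action on $I\times X^\circ$.
Write $g=w(s_1,\ldots,s_5)$ in $P_1$. By Proposition~\ref{pro:reduction}(ii), the
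permutations $\beta(g)$ and $\rho(w(t_1,\ldots,t_5))$ agree on all but finitely many of
these sets. They therefore differ by an element of $\Sp$, so $\beta(g)\in H$. Since
$\Lambda^*$ is perfect, $\beta(\Lambda^*)\leq[H,H]=L$.
\end{proof}

\begin{pro}[Two generators]\label{pro:two}
The group $L$ is generated by two elements.
\end{pro}

\begin{proof}
The group $H$ is generated by $\Alt(I)$, by $a,b,c$ on the first sheet, and by
$\rho(\Tc)$. Put $r=2+|\Tc|$, and choose $j$ with $2^{l_j}\geq4r$. Each of the $r$
generators $b,c,\rho(t)$ is the product of an element of $\Sp$ and an involution supported
in $I\times[1^{l_j}]\times Z$ or in $I\times[0^{l_j}]\times Z$. Call these involutions
$e_1,\ldots,e_r$. Choose $V=V_{l,n}$, with $l\geq l_j$, such that $A=\Alt(V)$ contains the
$r$ elements of $\Sp$ just used, as well as $a$ and $\Alt(I)$. Then $A\leq L$ and
$H=\langle A,e_1,\ldots,e_r\rangle$.

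Each $e_i$ is supported on at most $|V|/(4r)$ cells. Replace the $e_i$ by $A$-conjugates,
and add a further $A$-conjugate $e_{r+i}$ of each $e_i$, so that $e_1,\ldots,e_{2r}$ are
supported on pairwise disjoint sets of cells $V_1,\ldots,V_{2r}$. We can do this leaving at
least half of the cells unused. The involution $e=e_1\cdots e_{2r}$ belongs to $[H,H]=L$.

Fix two unused cells $u,u'$. The three-cycles $\tau_v=(v\,u\,u')$ generate $A$. The
conjugate $e_i\tau_ve_i$ equals $e\tau_ve$ if $v\in V_i$, and equals $\tau_v$ otherwise.
Also $e_i$ commutes with $e$. Thus $\langle A,e\rangle$ is normal in $H$, and simplicity
gives $L=\langle A,e\rangle$.

Let $\tau$ be a three-cycle of unused cells. A finite alternating group is generated by a
given three-cycle and one further element, so $A=\langle\tau,y\rangle$ for some $y$. Since
$e$ and $\tau$ commute and have coprime orders, $L=\langle e\tau,y\rangle$.
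\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:A}}
\begin{proof}
Define $\Cc$ by those of the three properties that $\Lambda$ has, and carry out the
construction. By Propositions~\ref{pro:containment}, \ref{pro:embedding}
and~\ref{pro:two}, the group $L$ is the alternating full group of a minimal expansive
action, is two-generated, and contains $\Lambda$. It is infinite and simple, and
$L\in\Cc$ by \eqref{eq:H}. This gives (i) and (ii). An infinite simple group is not
virtually nilpotent, so $L$ does not have polynomial growth by Gromov's theorem
\cite{Gro81}. This gives (iii).

By \eqref{eq:slow}, \eqref{eq:H} and Lemma~\ref{lem:relations}(iii), the set
$\rho(\Sigma_j')$ generates $H$, and $\omega(\rho(\Sigma_j'))\leq e^{2/j}$. Put
$k=[H:L]$. By Schreier's lemma, $L$ has a generating set $S$ whose elements have length at
most $2k$ in $\rho(\Sigma_j')$. Then $\omega(S)\leq e^{4k/j}$. Letting $j\to\infty$
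proves (iv).
\end{proof}

\subsection{F\o lner functions and coarsely incomparable groups}\label{subsec:folner}
Call one sequence of choices in Subsection~\ref{subsec:sequence} a \emph{run}. We now use
two freedoms at stage $j$: the set $\Rc_j$ may be enlarged, and $q_j$ is chosen after
$l_j$. Put
\[
 m_j=2^{l_j+7},\qquad S_*=(a,b,c,d,f_0).
\]

\begin{lem}[A lower bound at a scale fixed in advance]\label{lem:lower}
In every run, the group $G_0$ is residually finite, belongs to $\Cc$, and satisfies
\[
 \Fol_{\rho(\Sigma_0)}(m_j)\geq\Fol_{S_*}(m_j)>q_j\qquad(j\geq1).
\]
\end{lem}

\begin{proof}
The action on the first sheet embeds $G_0$ in $H$ and makes $S_*$ a subfamily of
$\rho(\Sigma_0)$. This gives $G_0\in\Cc$ and the first inequality. For each $j$ and all
large $l$, the group $G_0$ permutes the sets $[v]\times[u]$ with $|v|=l$ and $|u|=n_j$.
These finite partitions separate points, so $G_0$ is residually finite.

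For $r=1,2,3$, choose $g_r\in\Gr$ of length less than $2^{l_j+4}$ that maps $[0^{l_j+4}]$
onto the cylinder $O_r$ of stage $j$. This is possible because $\Gr$ is transitive on the
$2^{l_j+4}$ cylinders of that length. The involution $v_r=g_r^{-1}f_0g_r$ has length less
than $m_j/4$ and acts on $[0^{l_j+4}]\times Z$ as $\id\times u_r$.

Let $A\subset G_0$ satisfy \eqref{eq:folner} for $S_*$ and $m_j$. Then
$|v_rA\mathbin\triangle A|\leq|A|/4$. Join $x$ and $v_rx$ by an edge labeled $r$ whenever
both lie in $A$. There are at least $\frac32\cdot\frac78|A|>|A|$ edges, so there is a cycle
of length at most $|A|$. Its consecutive labels are distinct. It gives a relation among the
$v_r$, and hence among the $u_r$. Thus $|A|>q_j$.
\end{proof}

Groups of intermediate growth with arbitrarily large F\o lner functions were first
constructed by Erschler \cite{Ers06}. We derive the version we need from the preceding
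lemma.

\begin{lem}[Lower bounds at all large scales]\label{lem:all-scales}
For every $F:\N\to\N$, there is a finitely generated residually finite torsion group
$\Lambda_F$ of subexponential growth with the following property. If $S$ is finite and
$\langle S\rangle$ contains $\Lambda_F$, then $\Fol_S(m)\geq F(m)$ for all large $m$.
\end{lem}

\begin{proof}
Put $F^*(m)=1+\max_{k\leq m^2}F(k)$. Make two runs with $\Lambda=1$ and with all three
properties selected in $\Cc$; primes refer to the second run. Alternate between them,
making the choices in the order
\[
 l_1,\ l_1',\ q_1,\ l_2,\ q_1',\ l_2',\ q_2,\ l_3,\ \ldots
\]
We can thus arrange
\[
 m_j<m_j'<m_{j+1},\qquad q_j=F^*(m_j'),\qquad q_j'=F^*(m_{j+1}).
\]
By Lemma~\ref{lem:lower}, the F\o lner function of $G_0$ exceeds $F^*$ on $[m_j,m_j']$, and
that of $G_0'$ exceeds $F^*$ on $[m_j',m_{j+1}]$. Put $\Lambda_F=G_0\times G_0'$. If
$\Lambda_F\leq\langle S\rangle$, then \eqref{eq:subgroup} gives
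$\Fol_S(m)\geq F^*(\lfloor m/C\rfloor)\geq F(m)$ for large $m$.
\end{proof}

\begin{thm}[Continuum many coarsely incomparable overgroups]\label{thm:continuum}
Let $\Lambda$ be a countable amenable RLF group. There are groups $L_\lambda$,
$\lambda\in\{0,1\}^\N$, satisfying the conclusions of Theorem~\ref{thm:A}, such that
$L_\lambda$ does not coarsely embed in $L_\mu$ whenever $\lambda\ne\mu$.
\end{thm}

\begin{proof}
Take $\Cc$ as in the proof of Theorem~\ref{thm:A}, so that $W(P)$ is amenable. Suppose that
finitely many runs have completed stage $j-1$, and single out one of them. Perform stage $j$
in the following order.

First do Step~1 in the distinguished run. This determines its scale $m=m_j$. In each other
run, include $\Rc(\theta_j,\Sigma_0,jm)$ in $\Rc_j$, where $\theta_j$ is the homomorphism of
that run, and complete the stage. Let $M$ be the largest of the finite numbers
$\Fol_{\theta_j(\Sigma_0)}(jm)$ over these other runs. Finally, do Step~2 in the
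distinguished run with $q_j=jM$.

Let $\rho$ come from any continuation of the distinguished run, and $\rho'$ from any
continuation of another one. Lemmas~\ref{lem:lower} and~\ref{lem:relations}(ii), together
with \eqref{eq:H}, give
\begin{equation}\label{eq:oscillation}
 \Fol_{\rho(\Sigma_0)}(m)>jM\geq j\,\Fol_{\rho'(\Sigma_0)}(jm).
\end{equation}

Start with two runs. Perform successive stages so that each current run is distinguished
once, then replace every run by two copies of itself, and repeat. This produces a run for
every $\lambda\in\{0,1\}^\N$, with groups $L_\lambda\leq H_\lambda$. If $\lambda\ne\mu$,
then \eqref{eq:oscillation} holds for $\rho=\rho_\lambda$ and $\rho'=\rho_\mu$ at infinitely
many stages $j$. By \eqref{eq:coarse}, $H_\lambda$ does not coarsely embed in $H_\mu$. The
same holds for their finite-index subgroups $L_\lambda$ and $L_\mu$.
\end{proof}

\subsubsection*{Proofs of Theorems~\ref{thm:B} and~\ref{thm:C}}
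\begin{proof}[Proof of Theorem~\ref{thm:B}]
The regular wreath product $\Lambda_{\exp}=(\Z/2\Z)\wr_\Gr\Gr$ is a finitely generated
amenable torsion group. It is residually finite, since its quotients
$(\Z/2\Z)\wr(\Gr/N)$, with $N$ normal of finite index, separate its elements. It has
exponential growth, since the lamps along a geodesic of length $n$ in $\Gr$ can be set
independently by words of length $O(n)$.

Apply Theorem~\ref{thm:continuum} to the RLF amenable torsion group
$\Lambda\times\Lambda_{\exp}\times\Lambda_F$. The resulting groups are two-generated,
infinite, simple, amenable and torsion, and they satisfy (i) and (iv). They have exponential
growth because they contain $\Lambda_{\exp}$, and this growth is non-uniform by
Theorem~\ref{thm:A}(iv). Lemma~\ref{lem:all-scales} gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
A group of locally subexponential growth is amenable. So the first two assertions follow
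from Theorem~\ref{thm:continuum}. Every countable abelian group embeds in the RLF group
$\Q^{(\N)}\oplus(\Q/\Z)^{(\N)}$, and every countable locally finite group embeds in the
locally finite group $\Sp(0,\infty)$. Applying Theorem~\ref{thm:A} to these two groups gives
the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar98}
L.~Bartholdi, \emph{The growth of Grigorchuk's torsion group},
Internat. Math. Res. Notices (1998), no.~20, 1049--1054.

\bibitem{BE12}
L.~Bartholdi and A.~Erschler, \emph{Growth of permutational extensions},
Invent. Math. \textbf{189} (2012), 431--455.

\bibitem{BE14}
L.~Bartholdi and A.~Erschler, \emph{Imbeddings into groups of intermediate growth},
Groups Geom. Dyn. \textbf{8} (2014), 605--620.

\bibitem{BE15}
L.~Bartholdi and A.~Erschler, \emph{Ordering the space of finitely generated groups},
Ann. Inst. Fourier \textbf{65} (2015), 2091--2144.

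\bibitem{DKLT}
T.~Delabie, J.~Koivisto, F.~Le~Ma\^itre and R.~Tessera,
\emph{Quantitative measure equivalence between amenable groups},
Ann. H. Lebesgue \textbf{5} (2022), 1417--1487; arXiv:2002.00719.

\bibitem{Ers06}
A.~Erschler, \emph{Piecewise automatic groups},
Duke Math. J. \textbf{134} (2006), 591--613.

\bibitem{Gri85}
R.~I.~Grigorchuk, \emph{Degrees of growth of finitely generated groups, and the theory of
invariant means}, Math. USSR-Izv. \textbf{25} (1985), 259--300.

\bibitem{Gro81}
M.~Gromov, \emph{Groups of polynomial growth and expanding maps},
Publ. Math. IH\'ES \textbf{53} (1981), 53--73.

\bibitem{dlH}
P.~de~la~Harpe, \emph{Topics in Geometric Group Theory},
University of Chicago Press, 2000.

\bibitem{KS}
S.~Kionke and E.~Schesler, \emph{From telescopes to frames and simple groups},
J. Comb. Algebra; arXiv:2304.09307.

\bibitem{Nek18}
V.~Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of intermediate
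growth}, Ann. of Math. (2) \textbf{187} (2018), 667--719.

\bibitem{NekDyn}
V.~Nekrashevych, \emph{Simple groups of dynamical origin},
Ergodic Theory Dynam. Systems \textbf{39} (2019), 707--732.

\bibitem{NekSub}
V.~Nekrashevych, \emph{Substitutional subshifts and growth of groups}, arXiv:2008.04983.

\bibitem{SS26}
R.~Sauer and E.~Schesler, \emph{Non-uniform exponential growth and the decay of growth rates
in growing dimensions}, arXiv:2605.30163.

\bibitem{Sch25}
E.~Schesler, \emph{Finitely generated infinite torsion groups that are residually finite
simple}, Adv. Math. \textbf{479} (2025), 110441.

\bibitem{Zha26}
Y.~Zhang, \emph{Orbital graph structure of alternating full groups and simple torsion amenable
groups of exponential growth}, arXiv:2611.19571.

\end{thebibliography}

\end{document}
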